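\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mean}{\mathbb{E}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bpi}{\bar{\pi}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Gradient estimates and rotation invariance]{Gradient estimates and rotation invariance of correlations in interface and Ising models}
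\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two-point functions on $\Z^d$, $d\geq2$, that are reflection positive in the coordinate and in the diagonal hyperplanes. We show that this alone yields derivative estimates of every order, and that the Fourier transform is isotropic up to a universal relative error $O(|k|^2)$. For the $\nabla\phi$ model at zero tilt with any even convex potential we deduce asymptotics for discrete derivatives of the covariance. If $V''$ is bounded from below, these include the second derivative of the annealed Green function of the Helffer--Sj\"ostrand walk, without any off-diagonal hypothesis. For the nearest-neighbour Ising model in every dimension, in particular for $d=3$, we prove that the critical two-point function is asymptotically rotation invariant, with a polynomial rate. By means of corner transfer matrices we then show that every subsequential scaling limit of the spin correlations, of all orders, is invariant under the full Euclidean group.
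\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The covariance of the $\nabla\phi$ interface model with convex potential $V$ is the annealed Green function of a random walk among the time-dependent conductances $V''(\nabla\phi_t)$, cf.\ \cite{GOS01,AT21}. Correlations of gradients are thus second derivatives of an annealed Green function. For $V''$ bounded from above and below, Delmotte and Deuschel \cite{DD05} obtained in this way the optimal decay $|x|^{-d}$; asymptotics under further hypotheses are in \cite{CF15}. Deuschel, Kumagai and Slowik \cite{DKS23} used entropy to remove the upper bound on the conductances from the on-diagonal estimates. Their bounds on the Green function require an off-diagonal hypothesis, and they leave open the local limit theorem and the lower bound for the second derivative. For degenerate potentials the literature is mainly concerned with the fluctuations of the height, cf.\ \cite{MP22,Da23,Se24}; see \cite{BCS26} for scaling limits and covariance decay in a class of non-convex potentials with bounded second derivative.

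In this paper we ask how much regularity the covariance has for reasons of symmetry alone. No edge of $\Z^d$ crosses a hyperplane $x_i=0$ or $x_i=\pm x_j$, so a nearest-neighbour model is reflection positive in all of them. We show that this gives gradient estimates of all orders, with no ellipticity. It also gives isotropy: the analytic continuations provided by the coordinate and by the diagonal reflections have complementary cuts, and Schwarz's lemma then leaves no room for a dependence on the angle.

Since the argument does not see the interaction, it applies to models whose limit is not expected to be Gaussian. The emergence of rotation invariance in the critical Ising model is known for $d=2$, where the model is exactly solvable \cite{Pi12,CHI15,DKKMO20}, and for the two-point function in high dimension by the lace expansion \cite{Sa07}. For $d=3$ it is a long-standing problem, cf.\ the survey \cite{DC22}. We prove it here, without assuming that the scaling limit is unique or scale invariant.

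The tools are classical. Spectral representations from reflection positivity are standard, cf.\ \cite{FILS78}. Aizenman and Duminil-Copin \cite{AD21} already used coordinate and diagonal reflections together, to obtain a sliding-scale infrared bound and a first-order gradient estimate. The passage from separate to joint analyticity is the flat tube theorem, used in a similar way in \cite{OS75}. Corner transfer matrices are due to Baxter \cite{Ba82}, and their interpretation as boosts in integrable models to Thacker \cite{Th86}. Our passage from two to $n$ points is modelled on the theorems of Reeh--Schlieder, Bisognano--Wichmann \cite{BW75} and Borchers \cite{Bo92}. Finally, we recall from informal online material, for which we cannot give a reference, the idea that positivity in all mirrors of the cubic lattice forces a scale-covariant Ising limit to be isotropic. We claim no priority for that idea.

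\subsection{The models}
Let $d\geq2$, let $|\cdot|$ be the Euclidean norm, and set
\[
 \cN=\{e_i\}_{i}\cup\{e_i\pm e_j\}_{i<j},\qquad \theta_vx=x-2\,\frac{x\cdot v}{|v|^2}\,v\quad(v\in\cN).
\]
Each $\theta_v$ preserves $\Z^d$. We write $(-1)^x=(-1)^{x_1+\dots+x_d}$ and call $x\in\Z^d$ even or odd accordingly. Further, $\nabla_hG(x)=G(x+h)-G(x)$, $\T^d=\R^d/2\pi\Z^d$, and
\[
 \cE(k)=2\sum_{i=1}^d(1-\cos k_i),\qquad \bpi=(\pi,\dots,\pi),\qquad \Sigma=2\pi\Z^d\cup(\bpi+2\pi\Z^d).
\]

\begin{assumption}\label{ass:rp}
The function $G\colon\Z^d\to\R$ satisfies the following conditions.
\begin{enumerate}[(i)]
\item $G$ is invariant under permutations and sign changes of the coordinates.
\item There is an even measure $S$ on $\T^d\setminus\{0\}$ with $\int\cE\,\md S<\infty$ such that
\[
 G(0)-G(x)=(2\pi)^{-d}\int(1-\cos k\cdot x)\,S(\md k).
\]
\item For every $v\in\cN$ and every finitely supported $f$ on $\{x\in\Z^d:x\cdot v\geq0\}$ with $\sum_xf(x)=0$,
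\[
 \sum_{x,y}f(x)\overline{f(y)}\,G(x-\theta_vy)\geq0.
\]
\end{enumerate}
\end{assumption}

We regard $S$ as a periodic measure on $\R^d$. It has the symmetries of $G$. Sometimes we also use reflections through midpoints of edges.

\begin{assumption}\label{ass:bond}
For $v=e_1$ and $f$ as above, $\sum_{x,y}f(x)\overline{f(y)}\,G(x-\theta_{e_1}y+e_1)\geq0$.
\end{assumption}

\emph{The interface model.} Let $V\colon\R\to[0,\infty]$ be even, convex and finite near $0$, with $V(0)=0$ and $V(t)\to\infty$ as $t\to\infty$. This includes $V(t)=|t|$ and uniformly distributed Lipschitz functions. Let $\Lambda_m=\{0,\dots,m-1\}^d$ and $H_m=\sum_{e\subset\Lambda_m}V(\nabla\phi(e))$. For a shift-invariant law $\nu$ of a field $\phi\colon\Z^d\to\R$ modulo constants, let $\mathcal F_m(\nu)$ be the relative entropy of the law of $(\phi(x)-\phi(0))_{x\in\Lambda_m\setminus\{0\}}$ with respect to $e^{-H_m}\md\phi$. By Sheffield's results \cite[Chapters 2--4 and 8]{Sh05} (strict convexity of the surface tension, and uniqueness of the minimal phase of given slope for real heights), the specific free energy $\mathcal F(\nu)=\lim_mm^{-d}\mathcal F_m(\nu)$ has a unique minimiser $\mu$, and $\mu$ is an ergodic gradient Gibbs measure of tilt zero. We write $\mean$ for its expectation and set
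\[
 G_V(x)=-\tfrac12\,\mean\bigl[(\phi(x)-\phi(0))^2\bigr].
\]

\emph{The Ising model.} Let $\langle\cdot\rangle_\beta$ be the infinite-volume limit, with free boundary conditions, of the measures proportional to $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y)$, where $\sigma_x=\pm1$ and $\beta>0$. Let $G_\beta(x)=\langle\sigma_0\sigma_x\rangle_\beta$ and let $\beta_c$ be the critical point. We use the following standard facts.
\begin{enumerate}[({I}1)]
\item The state is invariant under all lattice symmetries. It is reflection positive in the hyperplanes $x\cdot v=h$, $v\in\cN$, $h\in\frac12|v|^2\Z$, being a limit of finite-volume states with this property \cite{FILS78}. Hence $G_\beta$ satisfies Assumptions \ref{ass:rp} and \ref{ass:bond}.
\item $G_\beta(x)\leq G_\beta(me_1)$ if $|x|_\infty\geq m\geq0$ \cite{MMS77}.
\item Odd correlations vanish, and $0\leq\langle\sigma_{x_1}\cdots\sigma_{x_{2n}}\rangle_\beta\leq\sum_{\text{pairings}}\prod G_\beta(x_i-x_l)$ \cite{Ne75}.
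\item $G_\beta(x)\leq\sum_{|y|_\infty=m}G_\beta(y)G_\beta(x-y)$ if $|x|_\infty>m\geq1$, and $G_{\beta_c}(me_1)\geq cm^{1-d}$ \cite{Si80}.
\end{enumerate}

\subsection{Main results}
The constants in our first theorem depend only on $d$ and on the indicated parameters.

\begin{theorem}[Gradient estimates and isotropy]\label{thm:general}
Let $G$ satisfy Assumption \ref{ass:rp}.
\begin{enumerate}[(i)]
\item Outside $\Sigma$ the measure $S$ has a smooth density, again denoted by $S$, and
\begin{equation}\label{eq:symbol}
 |\partial^\alpha S(k)|\leq C_\alpha\,\mathrm{dist}(k,\Sigma)^{-|\alpha|}\,S(k).
\end{equation}
Moreover, $s(r):=S(re_1)\leq C\,(G(0)-G(e_1))\,r^{-2}$ for $0<r\leq1$.
\item If $0<\cE(k)=\cE(k')\leq2$, then
\begin{equation}\label{eq:iso}
 S(k)\leq\bigl(1-\tfrac14\cE(k)\bigr)^{-8(d-1)}\,S(k').
\end{equation}
The same holds for $S(\bpi+\cdot)$.
\item Let Assumption \ref{ass:bond} hold as well, and let $G^{\mathrm{rad}}$ be the piecewise linear interpolation of $m\mapsto G(me_1)$. Then, for $x\neq0$, $n\geq1$, unit vectors $h_i\in\Z^d$ and $\varepsilon\in(0,1)$,
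\begin{align}
 |\nabla_{h_1}\cdots\nabla_{h_n}G(x)|&\leq C_n\,|x|^{-d-n}\,s(1/|x|),\label{eq:grad}\\
 |G(x)-G^{\mathrm{rad}}(|x|)|&\leq C_\varepsilon\,|x|^{-d-2+\varepsilon}\,s(1/|x|).\label{eq:rad}
\end{align}
\end{enumerate}
\end{theorem}

Let $\Gamma$ be the fundamental solution of $-\Delta$ on $\R^d$.

\begin{theorem}[Local limit theorem for derivatives of the covariance]\label{thm:interface}
For every $V$ as above there are $\kappa,\kappa'\in[0,\infty)$ such that, for all $n\geq1$ and all even $h_1,\dots,h_n\in\Z^d$, as $|x|\to\infty$,
\begin{equation}\label{eq:llt}
 \nabla_{h_1}\cdots\nabla_{h_n}G_V(x)=\bigl(\kappa+(-1)^x\kappa'\bigr)\,\partial_{h_1}\cdots\partial_{h_n}\Gamma(x)+o\bigl(|x|^{2-d-n}\bigr).
\end{equation}
If $V\in C^2(\R)$ and $V''\geq c>0$, then $\kappa'=0$, $1/\mean[V''(\nabla_{e_1}\phi(0))]\leq\kappa\leq1/c$, and up to two of the $h_i$ may be odd. In particular, in this case
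\[
 \mathrm{Cov}\bigl(\nabla_{e_i}\phi(0),\nabla_{e_j}\phi(x)\bigr)=-\kappa\,\partial_i\partial_j\Gamma(x)+o(|x|^{-d}).
\]
\end{theorem}

\begin{remark}
The conditions $V''\geq c$ and $\mean[V'']<\infty$ are the conditions imposed on the conductances in \cite{DKS23}. Whenever the Helffer--Sj\"ostrand representation holds, $G_V$ is the annealed Green function up to an additive constant. For these environments, Theorem \ref{thm:interface} therefore gives the local limit theorem for its second derivative, and the matching lower bound in the directions where $\partial_i\partial_j\Gamma\neq0$, with no off-diagonal hypothesis. Our method says nothing about non-zero tilt, correlations at different times, or general ergodic conductances.
\end{remark}

We turn to the Ising model.

\begin{theorem}[Isotropy of the critical two-point function]\label{thm:two}
For all $d\geq2$ and $\varepsilon>0$, as $|x|\to\infty$,
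\[
 \langle\sigma_0\sigma_x\rangle_{\beta_c}=\bigl(1+O(|x|^{-1+\varepsilon})\bigr)\,\langle\sigma_0\sigma_{\lfloor|x|\rfloor e_1}\rangle_{\beta_c}.
\]
\end{theorem}

Let $[y]\in\Z^d$ be obtained by rounding each coordinate of $y\in\R^d$ towards zero. Given sequences $\beta_j>0$, $\zeta_j>0$ and $L_j\to\infty$, define for a configuration $x=(x_1,\dots,x_n)$ of distinct points of $\R^d$
\[
 W^{(j)}_n(x)=\zeta_j^{-n/2}\,\bigl\langle\sigma_{[L_jx_1]}\cdots\sigma_{[L_jx_n]}\bigr\rangle_{\beta_j}.
\]
We say that $v\in\cN$ \emph{separates} $x$ if the numbers $x_i\cdot v$ are distinct. Let $U_n$ be the set of configurations whose separating directions span $\R^d$. Outside $U_n$ at least two directions fail to separate, so the complement of $U_n$ lies in finitely many subspaces of codimension two. Hence $U_n$ is open, connected and of full measure. Note that $U_2=\{x_1\neq x_2\}$.

\begin{theorem}[Euclidean invariance of scaling limits]\label{thm:main}
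Let $d\geq2$ and suppose that $\sup_jW^{(j)}_2(0,x)<\infty$ for every $x\neq0$. Then there is a subsequence along which, for every $n$, $W_n^{(j)}$ converges locally uniformly on $U_n$. Every such limit $W_n$ extends to a real analytic function of $n$ distinct points, and
\[
 W_n(Rx_1+z,\dots,Rx_n+z)=W_n(x_1,\dots,x_n)\qquad\forall\,R\in O(d),\ z\in\R^d.
\]
\end{theorem}

\begin{remark}
(i) Non-zero limits exist at $\beta_c$. By (I4), $m^dG_{\beta_c}(me_1)\to\infty$. Let $L_j$ be the times at which this sequence reaches a new maximum, and let $\zeta_j=G_{\beta_c}(L_je_1)$. Then $G_{\beta_c}(me_1)\leq(L_j/m)^d\zeta_j$ for $m\leq L_j$. By (I2) the hypothesis holds, and $W_2(0,e_1)=1$.

(ii) The hypothesis is necessary for convergence, so the theorem covers every scaling limit, critical or near-critical. We do not prove that the critical limit is unique, scale invariant or conformally invariant.
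\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:two} contains the proofs of Theorems \ref{thm:general} and \ref{thm:interface}; the key step is Proposition \ref{prop:plane}. Theorems \ref{thm:two} and \ref{thm:main} are proved in Section \ref{sec:ising}. Appendix \ref{app:rp} verifies Assumption \ref{ass:rp} for the interface model, and Appendix \ref{app:tech} recalls two lemmas from analysis.

\section{Estimates for the two-point function}\label{sec:two}

\subsection{Spectral representation along lines}
Let $\cK$ be the cone of functions
\[
 F(P)=\int_{[-1,1]}\frac{\varrho(\md u)}{1-uP},\qquad P\in(-1,1),
\]
with $\varrho$ a finite positive measure, and let $\cK_+$ be the subcone with $\varrho$ carried by $[0,1]$. Since $F(0)$ is the mass of $\varrho$, the cone $\cK$ is closed under pointwise limits. Set $\mathbb D=\C\setminus\{P\in\R:|P|\geq1\}$.

\begin{lemma}\label{lem:cone}
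Let $F\in\cK$, $F\neq0$.
\begin{enumerate}[(i)]
\item $\log F$ extends holomorphically to $\mathbb D$, with $|\im\log F|<\pi$.
\item $|\partial_t^lF(\cos t)|\leq C_l|\sin t|^{-l}F(\cos t)$. If $F\in\cK_+$, then $\sin t$ may be replaced by $\sin(t/2)$.
\item For $0<r\leq r'\leq1$ we have $F(\cos r')\leq2F(\cos r)$ and $r^2F(\cos r)\leq Cr'^2F(\cos r')$. As $r\to0$, $r^2F(\cos r)$ has a finite limit and $F(\cos r)$ has a limit in $(0,\infty]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $P\notin\R$ the numbers $1-uP$ lie on a segment through $1$ whose line misses $0$. Their reciprocals, and hence $F(P)$, lie in a sector of opening less than $\pi$ that contains $1$.

(ii) We have $1-u\cos t\geq\frac12\sin^2t$. Hence $|1-u\cos z|\geq\frac12(1-u\cos t)$ for complex $z$ with $|z-t|\leq c|\sin t|$, and Cauchy's estimate applies. For $u\geq0$ use $1-u\cos t\geq\sin^2(t/2)$ instead.

(iii) The function $1/(1-u\cos r)$ decreases in $r$ if $u\geq0$ and takes values in $[\frac12,1]$ if $u<0$. The function $(1-\cos r)/(1-u\cos r)$ increases in $r$ for all $u$.
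\end{proof}

Fix $v\in\cN$ and write $k=k'+tv$ with $k'\perp v$. Note that $t\in\pi\Z$ on $\Sigma$. For a real $\psi\in C_c^\infty(v^\perp)$ with support of diameter at most $1$, let $S_\psi$ be the image under $t$ of the measure $\psi(k')^2S(\md k)$ on $\R^d/2\pi\Z v$. It is an even measure on $\R/2\pi\Z$.

\begin{lemma}\label{lem:line}
Under Assumption \ref{ass:rp}, $S_\psi$ has a density $F(\cos t)$, $F\in\cK$, on $\{t\notin\pi\Z\}$. If $v=e_i$ and Assumption \ref{ass:bond} holds too, then $F\in\cK_+$ and this is the density on $\{t\notin2\pi\Z\}$.
\end{lemma}

\begin{proof}
With $\hat f(k)=\sum f(x)e^{ik\cdot x}$, Assumption \ref{ass:rp}-(iii) reads $\int\hat f(k)\overline{\hat f(\theta_vk)}\,S(\md k)\geq0$. It extends to rapidly decreasing $f$, as $G$ grows at most quadratically. Put $z=e^{it}$, let $p$ be a real polynomial with $p(\pm1)=0$, and let $\hat f$ be the sum of the translates of $\psi(k')p(z)$ by $2\pi\Z^d/2\pi\Z v$. Then $f$ is rapidly decreasing, vanishes for $x\cdot v<0$, and $\hat f(0)=0$. The translates live on disjoint $\theta_v$-invariant cylinders. Therefore
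\begin{equation}\label{eq:hankel}
 \int p(z)^2\,S_\psi(\md t)\geq0.
\end{equation}
The measure $\nu=4\sin^2t\,S_\psi$ is finite; let $\nu_l=\int z^l\,\md\nu$. Since $(1-z^2)^2=-4z^2\sin^2t$, inequality \eqref{eq:hankel} says that the bounded sequence $(-\nu_{l+2})_{l\geq0}$ has a positive semi-definite Hankel matrix. By Hamburger's theorem, $-\nu_{l+2}=\int\lambda^l\,\tau(\md\lambda)$ for a positive measure $\tau$ on $[-1,1]$.

The Poisson integral of $\nu$ at $\pm r$ is non-negative, that is, $\nu_0\pm2r\nu_1\geq2r^2\int(1\mp r\lambda)^{-1}\md\tau$ for $0<r<1$. Hence $\int(1-|\lambda|)^{-1}\md\tau<\infty$, the $\nu_l$ are summable, and $\nu$ has a continuous density. With $P=\cos t$,
\[
 \re\frac{z^2}{1-\lambda z}=\frac{1+\lambda P}{1-\lambda^2}-\frac{2(1-P^2)}{(1-\lambda^2)(1+\lambda^2-2\lambda P)}.
\]
Summing the Fourier series, we find an affine function $\ell$ such that
\[
 2\pi\,\frac{\md\nu}{\md t}=\ell(P)+\int\frac{4(1-P^2)\,\tau(\md\lambda)}{(1-\lambda^2)(1+\lambda^2-2\lambda P)}.
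\]
Taking $P=\pm1$ gives $\ell(\pm1)\geq0$, so $\ell(P)/(1-P^2)$ is a non-negative combination of $1/(1\pm P)$. Dividing by $4(1-P^2)$ proves the first claim.

If $v=e_i$, then $p(1)=0$ suffices for \eqref{eq:hankel}, and Assumption \ref{ass:bond} gives also $\int zp(z)^2\,\md S_\psi\geq0$. Thus $\nu'=|1-z|^2S_\psi$ satisfies $-\nu'_{l+1}=\int\lambda^l\,\md\tau'$ with $\tau'$ carried by $[0,1]$. Away from $t=0$ it therefore has the density
\[
 \frac1{2\pi}\Bigl(\nu_0'-2\int\frac{P-\lambda}{1+\lambda^2-2\lambda P}\,\tau'(\md\lambda)\Bigr),
\]
which is holomorphic in $P\in\C\setminus[1,\infty)$. By Stieltjes inversion, $F\in\cK_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}-(i)]
Write $t_v(k)=k\cdot v/|v|^2$. Lemmas \ref{lem:cone}-(ii) and \ref{lem:line}, tested against mollifiers of product form, give the inequalities between measures
\begin{equation}\label{eq:pure}
 |\partial_v^lS|\leq C_l\,|\sin t_v|^{-l}\,S\qquad\text{on }\{\sin t_v\neq0\}.
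\end{equation}
We claim that for $k\notin\Sigma$ there is a basis of vectors $v\in\cN$ with $|\sin t_v(k)|\geq cr$, where $r=\mathrm{dist}(k,\Sigma)$. Near $0$, choose $i$ with $|k_i|$ maximal, and take $e_i$ and, for each $j\neq i$, the vector $e_i\pm e_j$ with $|k_i\pm k_j|\geq|k_i|$. Shifts by $\Sigma$ do not change $|\sin t_v|$. By compactness, it remains to see that the $v$ with $\sin t_v(k)\neq0$ span $\R^d$ for each $k\notin\Sigma$. If $k_i\notin\pi\Z$ for some $i$, then $e_i$ and one of $e_i\pm e_j$ qualify, for each $j$. Otherwise the coordinates of $k/\pi$ are integers of both parities, and $e_i\pm e_j$ both qualify whenever the parities at $i$ and $j$ differ. This proves the claim.

On a ball of radius $c'r$ around $k$, \eqref{eq:pure} with $l=1$ and Gronwall's lemma, applied to mollifications, show that $S$ has a Lipschitz density with $\sup S\leq C\inf S$. By \eqref{eq:pure}, its pure derivatives of order $l$ in the basis directions are bounded by $C_lr^{-l}S(k)$. Rescale the ball to unit size and multiply by a cutoff. The Fourier transform then decays faster than any power in each basis direction, and \eqref{eq:symbol} follows. In particular, $S$ is either positive or identically zero on the connected set $\R^d\setminus\Sigma$.

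Letting $\psi^2$ tend to a point mass in Lemma \ref{lem:line}, we obtain that
\begin{equation}\label{eq:every}
 S(k'+tv)=F_{k'}(\cos t)\quad\text{with }F_{k'}\in\cK,\qquad\text{for all }v\in\cN,\ k'\perp v,\ t\notin\pi\Z.
\end{equation}
By \eqref{eq:symbol}, $s(1)\leq C\int(1-\cos k_1)\,\md S\leq C(G(0)-G(e_1))$. Lemma \ref{lem:cone}-(iii) gives the bound on $s(r)$.
\end{proof}

\begin{remark}\label{rem:pi}
The function $S(\bpi+\cdot)$ also satisfies \eqref{eq:every} and has the lattice symmetries. Under Assumption \ref{ass:bond}, the proof above applies near $\bpi$ with the basis $e_1,\dots,e_d$. In that case $S$ is smooth on $\T^d\setminus\{0\}$, and \eqref{eq:symbol} holds with $2\pi\Z^d$ in place of $\Sigma$.
\end{remark}

\subsection{Isotropy of the spectral density}

\begin{prop}\label{prop:plane}
Let Assumption \ref{ass:rp} hold, and fix $k_3,\dots,k_d$ and $c\in[\frac12,1)$. On the curve $\cos k_1+\cos k_2=2c$ we have $\max S\leq c^{-4}\min S$. The same holds for $S(\bpi+\cdot)$.
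\end{prop}

\begin{proof}
We use only \eqref{eq:every}, continuity and symmetry, and may assume that $S>0$. Let $S_0$ be the value of $S$ at the point of the curve with $k_1=k_2$, and set $g=\tanh(\frac14\log(S/S_0))$. On the curve write $\cos k_1=c+\delta$ and $\cos k_2=c-\delta$. By symmetry, $g=h(\delta^2)$ there, for a function $h$ on $[0,(1-c)^2]$ with $h(0)=0$. We extend $h$ holomorphically in two ways.

The map $\tanh$ sends the strip $|\im w|<\pi/2$ conformally onto $\mathbb D$, and the strip $|\im w|<\pi/4$ onto the unit disc. Let
\[
 \mathcal U=\bigl\{(\tanh w,\tanh w'):|\im w|+|\im w'|<\pi/2\bigr\}.
\]
For $(X,Y)=(\tanh w,\tanh w')$ we have $\tanh(w-w')=(X-Y)/(1-XY)$, and $\im\tanh z$ has the sign of $\sin(2\im z)$. Hence
\begin{equation}\label{eq:U}
 \im X>0>\im Y\quad\text{and}\quad\im\frac{X-Y}{1-XY}>0\qquad\Longrightarrow\qquad(X,Y),\,(Y,X)\in\mathcal U.
\end{equation}

\textit{Step 1: coordinate reflections.} Regard $g$ as a function of $(\cos k_1,\cos k_2)\in(-1,1)^2$. By \eqref{eq:every} and Lemma \ref{lem:cone}-(i), it extends in each variable to $\mathbb D$, with $|g|\leq1$. By Lemma \ref{lem:tube} it extends holomorphically to $\mathcal U$, with $|g|\leq1$. For $(X,Y)=(c+\delta,c-\delta)$ and $\im\delta>0$, the quotient in \eqref{eq:U} is $2\delta/(1-c^2+\delta^2)$, which has positive imaginary part if $|\delta|^2<1-c^2$. So $\delta\mapsto g(c+\delta,c-\delta)$ is holomorphic on this disc, slit along the real points with $|\delta|\geq1-c$. It is even. Hence $h$ extends to
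\[
 D_1=\{|z|<1-c^2\}\setminus[(1-c)^2,\infty).
\]

\textit{Step 2: diagonal reflections.} Write $k_1=p+q$, $k_2=p-q$, and regard $g$ as a function of $(X,Y)=(\cos p,\cos q)\in(-1,1)^2$. By \eqref{eq:every} for $v=e_1\pm e_2$, it again extends to $\mathcal U$, with $|g|\leq1$. In these variables the curve is $XY=c$, and with $\eta=X-Y$,
\[
 \delta^2=\sin^2p\,\sin^2q=(1-c)^2-\eta^2.
\]
For complex $\eta$ with $|\eta|^2<4c$ put $X,Y=\sqrt{c+\eta^2/4}\pm\eta/2$. If $\eta$ is real and $|\eta|<1-c$, then $X,Y\in(c,1)$. If $\im\eta>0$, then $XY=c$ forces $\im X>0>\im Y$, and the quotient in \eqref{eq:U} is $\eta/(1-c)$. So $g$ is holomorphic in $\eta$ on this disc, slit along the real points with $|\eta|\geq1-c$. It is even, because exchanging $p$ and $q$ changes the sign of $k_2$. Since $|z|<1-c^2$ implies $|(1-c)^2-z|<2(1-c)<4c$, the function $h$ extends to
\[
 D_2=\{|z|<1-c^2\}\setminus(-\infty,0].
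\]

\textit{Step 3.} The two extensions agree on $(0,(1-c)^2)$, hence on the connected set $D_1\cap D_2$. They define a holomorphic function on the whole disc $D_1\cup D_2=\{|z|<1-c^2\}$, bounded by $1$ and vanishing at $0$. By Schwarz's lemma,
\[
 |h(z)|\leq\frac{(1-c)^2}{1-c^2}=\frac{1-c}{1+c}\qquad\text{for }0\leq z\leq(1-c)^2.
\]
This says that $c^2\leq S/S_0\leq c^{-2}$ on the curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}-(ii)]
For $i=2,\dots,d$ in turn, move $k_i$ to $0$ while keeping $\cos k_1+\cos k_i=2c$ fixed. In each step $c\geq1-\cE(k)/4\geq\frac12$, so Proposition \ref{prop:plane} applies unless $c=1$, when there is nothing to do. Up to a sign, $k$ and $k'$ end at the same point of the first axis.
\end{proof}

\subsection{Discrete space-derivatives}
Let $\chi$ be a smooth radial function, supported in $|k|<1$ and equal to $1$ for $|k|\leq\frac12$. The small solution $r>0$ of $\cE(re_1)=\cE(k)$ is $|k|(1+O(|k|^2))$. Hence \eqref{eq:symbol} and \eqref{eq:iso} give
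\begin{equation}\label{eq:radialS}
 S(k)=s(|k|)\bigl(1+O(|k|^2)\bigr),\qquad0<|k|\leq1,
\end{equation}
and the analogous statement for $S(\bpi+\cdot)$. With $M(k)=\prod_{i=1}^n(e^{ik\cdot h_i}-1)$ we have
\begin{equation}\label{eq:fourier}
 \nabla_{h_1}\cdots\nabla_{h_n}G(x)=(2\pi)^{-d}\int_{\T^d\setminus\{0\}}e^{ik\cdot x}M(k)\,S(\md k).
\end{equation}
The integral converges for $n\geq1$, since $S(k)=O(|k|^{-2})$.

\begin{proof}[Proof of Theorem \ref{thm:general}-(iii)]
By Lemma \ref{lem:cone}-(iii), for $b>0$ and $N>d+b$,
\begin{equation}\label{eq:dyadic}
 \sum_{r=1,\frac12,\frac14,\dots}r^{d+b}\,s(r)\,(1+r|x|)^{-N}\leq C\,|x|^{-d-b}\,s(1/|x|).
\end{equation}
By Remark \ref{rem:pi}, $(1-\chi)S$ is smooth on $\T^d$, with derivatives $O(s(1))$. Its Fourier coefficients are $O(|x|^{-N}s(1))$ for every $N$, and can be neglected. Lemma \ref{lem:fourier}-(i) for $\chi MS$ and \eqref{eq:dyadic} with $b=n$ prove \eqref{eq:grad}.

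Next, let $\Phi(k)=\chi(k)(S(k)-s(|k|))$. In the notation of Lemma \ref{lem:fourier}, $\Phi_0(r)\leq Cr^2s(r)$ by \eqref{eq:radialS}, and $\Phi_N(r)\leq C_Ns(r)$ for all $N$ by \eqref{eq:symbol}. By interpolation, $\Phi_N(r)\leq C_{N,\varepsilon}r^{2-\varepsilon}s(r)$. So \eqref{eq:dyadic} with $b=2-\varepsilon$ yields
\[
 G(x)=\mathrm{const}+g(x)+O\bigl(|x|^{-d-2+\varepsilon}s(1/|x|)\bigr),
\]
where $g(x)=(2\pi)^{-d}\int(\cos k\cdot x-1)\chi(k)s(|k|)\,\md k$ is a smooth radial function on $\R^d$. Its second derivatives are $O(|x|^{-d-2}s(1/|x|))$, by \eqref{eq:dyadic} with $b=2$. Apply the last display at $x$, $me_1$ and $(m+1)e_1$, where $m=\lfloor|x|\rfloor$, and interpolate $g$ linearly between the last two points. This gives \eqref{eq:rad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interface}]
By Proposition \ref{prop:rp}, $G_V$ satisfies Assumption \ref{ass:rp}. By \eqref{eq:radialS} and Lemma \ref{lem:cone}-(iii), the limits
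\[
 \kappa=\lim_{k\to0}|k|^2S(k),\qquad\kappa'=\lim_{k\to0}|k|^2S(\bpi+k)
\]
exist and are finite. Split \eqref{eq:fourier} with the cutoffs $\chi$ and $\chi(\cdot-\bpi)$. The remaining part is smooth and contributes $O(|x|^{-N})$ for every $N$.

Put $M_0(k)=\prod_i(ik\cdot h_i)$. By \eqref{eq:symbol}, Lemma \ref{lem:fourier}-(iii) applies to $\chi\cdot(MS-\kappa M_0|k|^{-2})$ with $b=n-2$, so this function contributes $o(|x|^{2-d-n})$. The function $\chi M_0|k|^{-2}$ contributes $\partial_{h_1}\cdots\partial_{h_n}\Gamma(x)+O(|x|^{-N})$, because $(1-\chi)M_0|k|^{-2}$ is smooth and its high derivatives are integrable. If all $h_i$ are even, then $M(\bpi+k)=M(k)$. A possible atom of $S$ at $\bpi$ then does not contribute, and the same argument near $\bpi$ gives the term $(-1)^x\kappa'$. This proves \eqref{eq:llt}.

Let now $V''\geq c$. Then \eqref{eq:BL} gives the bounds on $\kappa$, and shows that $S$ is a bounded function near $\bpi$. So $\kappa'=0$, and $S(\bpi+k)$ has a finite limit $S_*$ by \eqref{eq:radialS} and Lemma \ref{lem:cone}-(iii). If at most two of the $h_i$ are odd, then $M$ vanishes at $\bpi$ to order $b=\max(n-2,0)$. The function $S_*M$ is smooth, and by Lemma \ref{lem:fourier}-(iii) the function $(S-S_*)M$ near $\bpi$ contributes $o(|x|^{-d-b})=o(|x|^{2-d-n})$.
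\end{proof}

\section{Rotation invariance of Ising scaling limits}\label{sec:ising}

\subsection{Compactness and analyticity}
Fix $v\in\cN$. On real local functions of the spins in $\{x\cdot v\geq0\}$ the form $(O,O')=\langle\theta_vO\cdot O'\rangle_\beta$ is non-negative, by (I1). The shift $T_v$ by $v$ is symmetric for this form. It is non-negative by reflection positivity in $x\cdot v=|v|^2/2$, and a contraction because $(O,T_v^mO)$ is bounded in $m$. By the spectral theorem,
\begin{equation}\label{eq:transfer}
 (O,T_v^mO')=\int_{[0,1]}\lambda^m\,\nu(\md\lambda),\qquad\|\nu\|_{\mathrm{TV}}^2\leq(O,O)(O',O'),
\end{equation}
with $\nu\geq0$ if $O=O'$. Moreover, Theorem \ref{thm:general} gives, uniformly in $\beta$,
\begin{equation}\label{eq:isingrad}
 |G_\beta(x)-G_\beta^{\mathrm{rad}}(|x|)|\leq C_\varepsilon|x|^{-d+\varepsilon}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:two}]
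By \eqref{eq:transfer}, the sequence $g_m=G_{\beta_c}(me_1)$ is decreasing and log-convex, with $g_0=1$. By (I4), $1\geq g_{m+1}/g_m\geq g_m^{1/m}\geq1-C(\log m)/m$ for $m\geq2$. Now divide \eqref{eq:isingrad} by $g_{\lfloor|x|\rfloor}\geq c|x|^{1-d}$.
\end{proof}

From now on we assume the hypothesis of Theorem \ref{thm:main}. By (I2) and (I3),
\begin{equation}\label{eq:bound}
 |\langle\sigma_{y_1}\cdots\sigma_{y_n}\rangle_{\beta_j}|\leq C(n,\delta)\,\zeta_j^{n/2}\qquad\text{if }|y_i-y_l|\geq\delta L_j\text{ for all }i\neq l.
\end{equation}
Fix a free ultrafilter on the indices $j$. \emph{All limits below are taken along it}, and we often drop $j$ from the notation. By \eqref{eq:bound}, $W_n=\lim W_n^{(j)}$ exists at every configuration of distinct points. Every subsequential limit arises in this way for some ultrafilter.

\begin{lemma}\label{lem:analytic}
Let $I=\{1,2\}$ or $I=\{1,\dots,d\}$, and $\R^I=\mathrm{span}\{e_i:i\in I\}$. Suppose that the directions in $\cN\cap\R^I$ that separate the configuration $x^0$ span $\R^I$. Then, on a neighbourhood of $x^0$ in $x^0+(\R^I)^n$, the convergence $W_n^{(j)}\to W_n$ is uniform and $W_n$ is real analytic.
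\end{lemma}

\begin{proof}
Choose a basis of $\R^I$ of separating directions. For $v$ in this basis and $1\leq l\leq n$, let $J$ consist of the $l$ indices $i$ with largest $x_i^0\cdot v$, and let $X\in(\R^I)^n$ have entries $v$ on $J$ and $0$ elsewhere. These vectors $X$ form a basis of $(\R^I)^n$. Their integer span contains $(q\Z^I)^n$ for some $q\in\mathbb N$.

Let $y$ be a lattice configuration with $y/L$ close to $x^0$, and let $w(m)$ be $\zeta^{-n/2}$ times the correlation at $y+mX$. If $l=n$, then $w$ is constant. Otherwise there is a lattice hyperplane orthogonal to $v$ that has the points $y_i$, $i\notin J$, on one side and the points $y_i-\lfloor\delta L\rfloor v$, $i\in J$, on the other, all at distance at least $\delta L$ from it. Here $\delta>0$ depends only on $x^0$. By \eqref{eq:transfer} and \eqref{eq:bound},
\[
 w(m)=\int_{[0,1]}\lambda^{m+\lfloor\delta L\rfloor}\,\nu(\md\lambda),\qquad\|\nu\|_{\mathrm{TV}}\leq C.
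\]
Hence $|w(1)-w(0)|\leq C/L$, and $z\mapsto w(zL)$ is interpolated by a holomorphic function on $\re z>-\delta/2$ that is bounded by $C$.

For each residue class $r\in(\Z^I/q\Z^I)^n$, define $W^{(j),r}_n$ like $W^{(j)}_n$, but round the coordinates in $I$ to the class $r$. By the first bound, $|W_n^{(j),r}(x)-W_n^{(j),r}(x')|\leq C(|x-x'|+1/L)$ near $x^0$. So these functions converge uniformly to a Lipschitz function $W_n^r$. By Montel's theorem, $W_n^r$ extends in each direction $X$ to a complex disc of fixed radius, with a uniform bound. By Lemma \ref{lem:tube} it is real analytic.

At a configuration separated by all $e_i$, $i\in I$, the same argument applies with $q=1$, so there $W_n^r$ does not depend on $r$. Such configurations are dense. Hence all $W_n^r$ coincide, and the lemma follows.
\end{proof}

Thus $W_n^{(j)}\to W_n$ locally uniformly on $U_n$ for all $n$. This topology is metrisable, so the convergence also holds along a subsequence. On $U_n$ the limit is real analytic and invariant under translations and lattice symmetries.

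\begin{lemma}\label{lem:W2}
$W_2(x,y)$ is a continuous function of $|x-y|$ alone.
\end{lemma}

\begin{proof}
We may assume that $W_2\not\equiv0$. By (I2), $W_2(0,2re_1)>0$ for some $r>0$. With $m=\lfloor rL\rfloor$, (I2) and (I4) give $G_\beta(2me_1)\leq Cm^{d-1}G_\beta(me_1)^2$. Hence $\lim L^{d-1}\zeta>0$. So at $[Lx]$ the right-hand side of \eqref{eq:isingrad} is $o(\zeta)$, and $W_2(0,x)=W_2(0,|x|e_1)$.
\end{proof}

\subsection{Corner transfer matrices}
Let $R_a$ be the rotation by the angle $a\pi/2$ in the plane of $e_1,e_2$. For each $j$ choose a cube $\Lambda$ centred at $0$ so large that, for $n\leq j$ points within distance $jL_j$ of $0$, the correlation in $\Lambda$ with free boundary conditions differs from the one in $\Z^d$ by at most $\zeta_j^{n/2}/j$. Set
\[
 Q=\{y\in\Lambda:y\cdot e_1\geq0,\ y\cdot e_2\geq0\},\qquad\Pi=\{y\in Q:y\cdot e_2=0\}.
\]
For an edge $e$ let $m_e\in\{1,2,4\}$ be the number of quadrants $R_iQ$, $i=0,\dots,3$, that contain it. For a configuration $x$ of $n\geq0$ points whose first two coordinates are non-negative, define a matrix, indexed by $\tau,\tau'\in\{\pm1\}^\Pi$, by
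\[
 A[x](\tau,\tau')=c\,\zeta^{-n/2}\sum_\sigma\ \prod_{i=1}^n\sigma_{[Lx_i]}\ \exp\Bigl(\beta\sum_{e=\{y,y'\}\subset Q}\frac{\sigma_y\sigma_{y'}}{m_e}\Bigr).
\]
The sum runs over all $\sigma\in\{\pm1\}^Q$ with $\sigma_y=\tau_y$ and $\sigma_{R_1y}=\tau'_y$ for $y\in\Pi$. We write $A=A[\emptyset]$ and choose $c>0$ such that $\Tr A^4=1$. Then $\Tr(A[x^0]A[x^1]A[x^2]A[x^3])$ is the normalised correlation in $\Lambda$ of the points $\bigcup_iR_ix^i$.

Reflecting $Q$ in its diagonal shows that $A[x]^{\top}=A[\theta_{e_1-e_2}x]$. No edge crosses the diagonal hyperplane. Summing over the spins on it last, and splitting the edges in it equally between the two sides, we can write $A=KK^\top$. Hence
\[
 A\geq0,
\]
and the powers $A^a$, $a>0$, are defined. Our aim is to show that $A^a$ implements $R_a$ in the limit.

For a configuration $x$ in the upper half-space $\{y\cdot e_2>0\}$, let $x'$ consist of its points with non-negative first coordinate and $x''$ of the others, and put $B[x]=A[x']\,A[R_{-1}x'']$. Since rounding commutes with the lattice symmetries,
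\begin{equation}\label{eq:gram}
 \lim\Tr(B[x]A^2)=W_n(x),\qquad\lim\Tr(B[x]B[y]^\top)=W_{2n}(x\cup\theta_{e_2}y)
\end{equation}
for $n$-point configurations $x,y$. For $x$ in the open first quadrant,
\begin{equation}\label{eq:quarter}
 B[x]=A[x]A,\qquad B[R_1x]=A\,A[x],\qquad A[x]A[x]^\top=B[x\cup\theta_{e_1}x].
\end{equation}

We index Schatten norms by the number of quadrants: $|X|_b=(\Tr|X|^{4/b})^{b/4}$ for $b>0$. This is a norm for $b\leq4$, and $|\cdot|_2$ is the Hilbert--Schmidt norm. H\"older's inequality, valid for all positive exponents, and the definitions give
\[
 |XY|_{b+b'}\leq|X|_b|Y|_{b'},\qquad|X|_b^2=|XX^\top|_{2b},\qquad|A^b|_b=1,\qquad|\Tr X|\leq|X|_4.
\]
By \eqref{eq:bound}, $|B[x]|_2$ is bounded in $j$. By \eqref{eq:quarter}, so is $|A[x]|_1$ for $x$ in the open first quadrant. Our aim is to prove that
\begin{equation}\label{eq:goal}
 \lim|E_a(x)|_{2+a}=0,\qquad\text{where }E_a(x)=A^aB[x]-B[R_ax]A^a.
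\end{equation}
We start with a single point.

\begin{lemma}\label{lem:one}
If $x$ is a point of the open first quadrant, then \eqref{eq:goal} holds for all $a\in(0,1)$.
\end{lemma}

\begin{proof}
Write $x=R_{b_0}x^*$, where $b_0\in(0,1)$, $x^*\cdot e_1>0$ and $x^*\cdot e_2=0$. For $b\in(0,2)$ put $V_b=B[R_bx^*]$. By \eqref{eq:gram} and Lemma \ref{lem:W2},
\[
 \lim\Tr(V_bV_{b'}^\top)=W_2(R_bx^*,R_{-b'}x^*)=\gamma(b+b')
\]
for a continuous function $\gamma$ on $(0,4)$. This kernel is positive semi-definite, so by Widder's theorem \cite{Wi34} there is a positive measure $\nu$ on $(0,\infty)$ with $\gamma(b)=\int\lambda^b\,\nu(\md\lambda)$.

Say that a sequence of matrices $\xi=(\xi_j)$ \emph{represents} $f\in L^2(\nu)$ if for every $\varepsilon>0$ there is a finite linear combination with
\[
 \Bigl\|f-\sum c_i\lambda^{b_i}\Bigr\|_{L^2(\nu)}<\varepsilon\qquad\text{and}\qquad\lim\Bigl|\xi-\sum c_iV_{b_i}\Bigr|_2<\varepsilon.
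\]
Since the Gram matrices converge, the two left-hand sides are then equal for every finite combination. Representation is a linear relation.

Let $\mathsf L$ and $\mathsf R$ be left and right multiplication by $A$. These are commuting non-negative operators for the Hilbert--Schmidt product. Set $\mathsf T=\mathsf R(\mathsf L+\mathsf R)^{-1}$, with $\mathsf T=0$ on the kernel of $\mathsf L+\mathsf R$, so that $0\leq\mathsf T\leq1$. For $b\in(0,1)$, \eqref{eq:quarter} gives $V_b=\mathsf RA[R_bx^*]$ and $V_{b+1}=\mathsf LA[R_bx^*]$. Hence
\begin{equation}\label{eq:resolvent}
 \mathsf T(V_b+V_{b+1})=V_b.
\end{equation}
The functions $\lambda^b(1+\lambda)$, $b\in(0,1)$, span a dense subspace of $L^2(\nu)$, by uniqueness of the Mellin transform. Both $\mathsf T$ and multiplication by $(1+\lambda)^{-1}$ are contractions. So \eqref{eq:resolvent} implies that if $\xi$ represents $f$, then $\mathsf T\xi$ represents $(1+\lambda)^{-1}f$. By iteration and Weierstrass' theorem, $h(\mathsf T)\xi$ represents $h((1+\lambda)^{-1})f$ for every $h\in C[0,1]$.

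Take $h(t)=t^{1-a}(1-t)^a$ and $\xi=V_{b_0}+V_{b_0+1}=(\mathsf L+\mathsf R)A[x]$. Then $h(\mathsf T)\xi=A^aA[x]A^{1-a}$ represents $\lambda^{b_0+a}$. Therefore $\lim|A^aA[x]A^{1-a}-B[R_ax]|_2=0$. Multiplying by $A^a$ on the right proves the lemma.
\end{proof}

\subsection{From one point to several}
Call a configuration $x$ \emph{admissible} if it lies in the upper half-space and the $2n$ numbers $x_i\cdot(e_1\pm e_2)$ are distinct. This condition is open, passes to subsets, and is preserved when all points are shifted by $te_1$. The next lemma replaces the Reeh--Schlieder theorem.

\begin{lemma}\label{lem:cont}
Let $J$ be a compact interval and $J'\subset J$ an infinite set. Let $x(t),y(t)$, $t\in J$, be admissible configurations that depend affinely on $t$ and move only in the first two coordinates. Then, for $t_0\in J$ and $\varepsilon>0$, there are finitely many $t_i\in J'$ and $c_i\in\R$, independent of $j$, such that
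\[
 \lim\Bigl|B[x(t_0)]-\sum c_iB[x(t_i)]\Bigr|_2+\lim\Bigl|B[y(t_0)]-\sum c_iB[y(t_i)]\Bigr|_2<\varepsilon.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:gram}, the kernel
\[
 K(t,t')=W_{2n}\bigl(x(t)\cup\theta_{e_2}x(t')\bigr)+W_{2n}\bigl(y(t)\cup\theta_{e_2}y(t')\bigr)
\]
is the Gram kernel of a curve $w$ in some Hilbert space. Admissibility of $x$ says precisely that $e_1+e_2$ and $e_1-e_2$ both separate $x\cup\theta_{e_2}x$. By Lemma \ref{lem:analytic} with $I=\{1,2\}$, $K$ is real analytic near the diagonal. Hence $w$ is smooth, with $\|w^{(l)}(t)\|^2=\partial_t^l\partial_{t'}^lK(t,t)\leq C^{l+1}(l!)^2$, and so it is real analytic on a neighbourhood of $J$. A vector orthogonal to $w(J')$ is therefore orthogonal to $w(J)$. Thus $w(t_0)$ lies in the closed linear span of $w(J')$, which is the claim.
\end{proof}

Call a configuration $z$ \emph{generic} if the $4n$ numbers $z_i\cdot(\pm e_1\pm e_2)$ are distinct.

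\begin{lemma}\label{lem:absorb}
Let $z$ be a generic configuration in the open first quadrant, let $a\in(0,1)$, and let $E=(E_j)$ be bounded in $|\cdot|_{1+a}$. If $\lim|EA|_{2+a}=0$, then $\lim|EA[z]|_{2+a}=0$. If $\lim|AE|_{2+a}=0$, then $\lim|A[z]E|_{2+a}=0$.
\end{lemma}

\begin{proof}
The configuration $y=z\cup\theta_{e_1}z$ is admissible. For $t$ sufficiently negative, $y+te_1$ lies in the open second quadrant, so that $B[y+te_1]=A\,A[R_{-1}(y+te_1)]$. By Lemma \ref{lem:cont}, for every $\varepsilon>0$ there is a sequence $Y$, bounded in $|\cdot|_1$, with $\lim|B[y]-AY|_2<\varepsilon$. By \eqref{eq:quarter},
\begin{align*}
 |EA[z]|_{2+a}^2=|EB[y]E^\top|_{4+2a}&\leq|EB[y]|_{3+a}\,|E|_{1+a}\\
 &\leq\bigl(|E|_{1+a}\,|B[y]-AY|_2+|EA|_{2+a}\,|Y|_1\bigr)\,|E|_{1+a}.
\end{align*}
The limit of the right-hand side is at most $C\varepsilon$. This proves the first claim, and the second follows by transposition.
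\end{proof}

\begin{prop}\label{prop:intertwine}
For every admissible configuration $x$ with distinct first coordinates there is $a(x)\in(0,1)$ such that \eqref{eq:goal} holds for $0<a<a(x)$.
\end{prop}

\begin{proof}
\textit{Step 1.} It suffices to prove the assertion for $x+te_1$, for uncountably many $t$. Indeed, there are then $a_0>0$ and a bounded infinite set $J'$ with $a(x+te_1)\geq a_0$ for $t\in J'$. Let $J$ be a compact interval containing $J'$ and $0$. After decreasing $a_0$, the configurations $R_a(x+te_1)$ are admissible for all $t\in J$ and $a<a_0$. Lemma \ref{lem:cont}, applied to $x+te_1$ and $R_a(x+te_1)$, and H\"older's inequality give
\[
 \lim\Bigl|E_a(x)-\sum c_iE_a(x+t_ie_1)\Bigr|_{2+a}<\varepsilon
\]
with $t_i\in J'$. Hence \eqref{eq:goal} holds for $x$.

\textit{Step 2.} We use induction on the number $n$ of points. The case $n=1$ follows from Lemma \ref{lem:one} and Step 1. Let $n\geq2$. For all but finitely many $t$ in some open interval, $z=x+te_1$ is generic and has a non-empty part $z'$ in the open first quadrant and a non-empty part $z''$ in the open second quadrant. For small $a$ the same is true of $R_az$, with parts $R_az'$ and $R_az''$. Put
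\[
 E'=A^aA[z']-A[R_az']A^a,\qquad E''=A^aA[R_{-1}z'']-A[R_{a-1}z'']A^a.
\]
These are bounded in $|\cdot|_{1+a}$, and
\[
 E_a(z')=E'A,\qquad E_a(z'')=AE'',\qquad E_a(z)=E'\,A[R_{-1}z'']+A[R_az']\,E''.
\]
For small $a$ the first two expressions tend to $0$, by the induction hypothesis. By Lemma \ref{lem:absorb}, so does the third. Step 1 completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Compactness was shown after Lemma \ref{lem:analytic}. For $x$ and $a$ as in Proposition \ref{prop:intertwine}, cyclicity of the trace and \eqref{eq:gram} give
\[
 |W_n(x)-W_n(R_ax)|=\lim\bigl|\Tr\bigl(E_a(x)A^{2-a}\bigr)\bigr|\leq\lim|E_a(x)|_{2+a}=0.
\]
Thus the real analytic function $\frac{\md}{\md a}W_n(R_ax)|_{a=0}$ vanishes on a non-empty open subset of $U_n$, and hence on the connected set $U_n$. The complement of $U_n$ has codimension at least two, so for almost every $x$ the whole circle $\{R_ax:a\in\R\}$ lies in $U_n$. Therefore $W_n\circ R_a=W_n$ almost everywhere, for every $a$.

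The $R_a$ and the lattice symmetries generate $O(d)$. So, for each $R\in O(d)$, we have $W_n\circ R=W_n$ almost everywhere, and by continuity on all of $U_n\cap R^{-1}U_n$. Any configuration $x$ of distinct points is mapped into $U_n$ by some rotation $R$. The value $W_n(Rx)$ does not depend on the choice of $R$, and it defines the required analytic, invariant extension.
\end{proof}

\appendix

\section{Reflection positivity of the interface measure}\label{app:rp}

\begin{prop}\label{prop:rp}
$G_V$ satisfies Assumption \ref{ass:rp}. If $V\in C^2(\R)$ and $V''\geq c>0$, then
\begin{equation}\label{eq:BL}
 \frac{\md k}{\mean[V''(\nabla_{e_1}\phi(0))]}\leq\cE(k)\,S(\md k)\leq\frac{\md k}{c}.
\end{equation}
\end{prop}

\begin{proof}
By uniqueness, $\mu$ has the lattice symmetries. So it suffices to consider $v=e_1$ and $v=e_1+e_2$, for which we use different tori. Let $\mathcal L=\Z^d$ in the first case, and let $\mathcal L$ be generated by $e_1\pm e_2,e_3,\dots,e_d$ in the second. Let $\nu_N$ be the Gibbs measure on $\mathcal T=\Z^d/2N\mathcal L$ with $\phi(0)=0$, and $Z_{\mathcal T}$ its partition function. We let $N$ run through the factorials, so that $\mathcal T$ is eventually tiled by translates of any given $\Lambda_m$.

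The reflection $\theta_v$ fixes the layers $x\cdot v=0$ and $x\cdot v=N|v|^2$ of $\mathcal T$ pointwise. Given the heights on them, the two halves of $\mathcal T$ are independent mirror copies. So $\nu_N$ is reflection positive.

If $H$ is convex on $\R^n$ and $H(0)=0$, then $\int e^{-bH}\leq b^{-n}\int e^{-H}$ for $0<b<1$. By Jensen's inequality, the mean of $H$ under the law proportional to $e^{-H}$ is therefore at most $n$. Since $V$ grows at least linearly, the gradients under $\nu_N$ are bounded in $L^1$, and by log-concavity in every $L^p$. Let $\nu$ be a limit point. We show that $\nu=\mu$.

Let $Z_m=\int e^{-H_m}\md\phi$, with $\phi(0)=0$, and fix $\delta>0$ with $V(2\delta)<\infty$. Under $Z_m^{-1}e^{-H_m}\md\phi$ we have $\max|\phi|\leq Cm^d$ with probability at least $\frac12$. The density of the boundary heights is even and log-concave, hence non-increasing along rays. By scaling, they all lie in $[-\delta/2,\delta/2]$ with probability at least $\exp(-Cm^{d-1}\log m)$. Restricting the heights on the boundaries of all tiles to $[-\delta,\delta]$, we obtain
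\[
 \limsup_{N\to\infty}\frac{-\log Z_{\mathcal T}}{|\mathcal T|}\leq\frac{-\log Z_m}{m^d}+\frac{C\log m}{m}\leq\frac{\mathcal F_m(\mu)}{m^d}+\frac{C\log m}{m}.
\]
So the left-hand side is at most $\mathcal F(\mu)$. Conversely, use as coordinates the gradients on a spanning tree of $\mathcal T$ that contains a spanning tree of each tile. Each of the fewer than $|\mathcal T|m^{-d}$ connecting gradients has entropy at most $C$. Subadditivity of entropy and $V\geq0$ give $-\log Z_{\mathcal T}\geq|\mathcal T|m^{-d}(\mathcal F_m(\nu_N)-C)$. By lower semicontinuity, $\mathcal F_m(\nu)\leq m^d\mathcal F(\mu)+C$ for all $m$. Hence $\nu$ minimises $\mathcal F$, and $\nu=\mu$.

This proves that $G_V$ is finite and satisfies Assumption \ref{ass:rp}-(iii). The L\'evy--Khintchine formula for the negative definite function $-G_V$ gives (ii). Its quadratic term is the atom at $0$ of the spectral measure of $\nabla\phi$, which vanishes because $\mu$ is ergodic with tilt zero.

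Finally, let $V''\geq c$. For a finitely supported real $g$ put $Y=\sum_e\nabla g(e)\nabla\phi(e)$. The Brascamp--Lieb inequality \cite{BL76} for $\nu_N$ gives $\mean[Y^2]\leq c^{-1}\|\nabla g\|_2^2$. The Cram\'er--Rao inequality for the conditional laws of $\mu$ on the lines $\phi+\R g$, followed by Jensen's inequality, gives $\mean[Y^2]\geq\|\nabla g\|_2^2/\mean[V''(\nabla_{e_1}\phi(0))]$. In Fourier variables these bounds are \eqref{eq:BL}.
\end{proof}

\section{Technical estimates}\label{app:tech}

The first lemma is the classical flat tube theorem of Bernstein, Malgrange and Zerner.

\begin{lemma}\label{lem:tube}
Let $g$ be continuous on $\R^N$. Suppose that in each variable, the others being real, $g$ extends holomorphically to the strip $|\im w_i|<b$ with $|g|\leq1$. Then $g$ extends holomorphically to $\{\sum_i|\im w_i|<b\}$, with $|g|\leq1$.

In particular, a continuous function on $(-\delta,\delta)^N$ that extends in each variable to the disc of radius $\delta$, with a uniform bound, is real analytic.
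\end{lemma}

\begin{proof}
Let $b'<b$. Shifting the contour in a single variable shows that the Fourier transform of $g(w)\exp(-\sum w_i^2)$ is bounded by $Ce^{-b'|\xi_i|}$ for each $i$, hence by $Ce^{-b'|\xi|_\infty}$. Fourier inversion provides the extension, with a bound $|g(w)|\leq C(w)$ that does not depend on $g$. Applying this to $g^m$ and letting $m\to\infty$ gives $|g|\leq1$. For the last claim substitute $\delta\tanh w_i$ and take $b=\pi/4$.
\end{proof}

\begin{lemma}\label{lem:fourier}
Let $\Phi$ be integrable, supported in $|k|<1$ and smooth outside $0$. Set
\[
 \Phi_N(r)=\max_{|\alpha|\leq N}\ \sup_{r/2\leq|k|\leq2r}r^{|\alpha|}|\partial^\alpha\Phi(k)|.
\]
\begin{enumerate}[(i)]
\item $\bigl|\int e^{ik\cdot x}\Phi(k)\,\md k\bigr|\leq C_N\sum_{r=1,\frac12,\frac14,\dots}r^d(1+r|x|)^{-N}\Phi_N(r)$.
\item $\Phi_N\leq C_{N'}\,\Phi_0^{1-N/N'}\Phi_{N'}^{N/N'}$ for $N<N'$.
\item Let $b>-d$. If $\Phi_N(r)=O(r^b)$ for all $N$ and $\Phi_0(r)=o(r^b)$ as $r\to0$, then the integral in (i) is $o(|x|^{-d-b})$.
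\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use a dyadic partition of unity and integrate by parts $N$ times. Part (ii) is the Landau--Kolmogorov inequality on an annulus. In (iii), part (ii) gives $\Phi_N(r)=o(r^b)$ for all $N$. Take $N>d+b$ in (i). For fixed $K$, the terms with $r|x|\in[1/K,K]$ are $o(|x|^{-d-b})$, while the others add up to at most $C(K^{-d-b}+K^{d+b-N})|x|^{-d-b}$. Let $K\to\infty$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AD21} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194 (2021).

\bibitem{AT21} S.~Andres and P.~A.~Taylor. Local limit theorems for the random conductance model and applications to the Ginzburg--Landau $\nabla\phi$ interface model. \emph{J. Stat. Phys.} 182 (2021).

\bibitem{Ba82} R.~J.~Baxter. \emph{Exactly Solved Models in Statistical Mechanics}. Academic Press, 1982.

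\bibitem{BW75} J.~J.~Bisognano and E.~H.~Wichmann. On the duality condition for a Hermitian scalar field. \emph{J. Math. Phys.} 16 (1975).

\bibitem{Bo92} H.-J.~Borchers. The CPT-theorem in two-dimensional theories of local observables. \emph{Comm. Math. Phys.} 143 (1992).

\bibitem{BL76} H.~J.~Brascamp and E.~H.~Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22 (1976).

\bibitem{BCS26} S.~Buchholz, C.~Cotar and F.~Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field. arXiv:2608.14526.

\bibitem{CHI15} D.~Chelkak, C.~Hongler and K.~Izyurov. Conformal invariance of spin correlations in the planar Ising model. \emph{Ann. of Math.} 181 (2015).

\bibitem{CF15} J.~G.~Conlon and A.~Fahim. Strong convergence to the homogenized limit of parabolic equations with random coefficients. \emph{Trans. Amer. Math. Soc.} 367 (2015).

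\bibitem{Da23} P.~Dario. Upper bounds on the fluctuations for a class of degenerate convex $\nabla\phi$-interface models. arXiv:2302.00547.

\bibitem{DD05} T.~Delmotte and J.-D.~Deuschel. On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to $\nabla\phi$ interface model. \emph{Probab. Theory Related Fields} 133 (2005).

\bibitem{DKS23} J.-D.~Deuschel, T.~Kumagai and M.~Slowik. Gradient estimates of the heat kernel for random walks among time-dependent random conductances. arXiv preprint, 2023.

\bibitem{DC22} H.~Duminil-Copin. 100 years of the (critical) Ising model on the hypercubic lattice. \emph{Proceedings of the ICM} 2022.

\bibitem{DKKMO20} H.~Duminil-Copin, K.~K.~Kozlowski, D.~Krachun, I.~Manolescu and M.~Oulamara. Rotational invariance in critical planar lattice models. arXiv:2012.11672.

\bibitem{FILS78} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon. Phase transitions and reflection positivity. I. \emph{Comm. Math. Phys.} 62 (1978).

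\bibitem{GOS01} G.~Giacomin, S.~Olla and H.~Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. \emph{Ann. Probab.} 29 (2001).

\bibitem{MP22} A.~Magazinov and R.~Peled. Concentration inequalities for log-concave distributions with applications to random surface fluctuations. \emph{Ann. Probab.} 50 (2022).

\bibitem{MMS77} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17 (1977).

\bibitem{Ne75} C.~M.~Newman. Gaussian correlation inequalities for ferromagnets. \emph{Z. Wahrsch. Verw. Gebiete} 33 (1975).

\bibitem{OS75} K.~Osterwalder and R.~Schrader. Axioms for Euclidean Green's functions II. \emph{Comm. Math. Phys.} 42 (1975).

\bibitem{Pi12} H.~Pinson. Rotational invariance of the 2d spin-spin correlation function. \emph{Comm. Math. Phys.} 314 (2012).

\bibitem{Sa07} A.~Sakai. Lace expansion for the Ising model. \emph{Comm. Math. Phys.} 272 (2007).

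\bibitem{Se24} M.~Sellke. Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality. arXiv:2402.18737.

\bibitem{Sh05} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304 (2005).

\bibitem{Si80} B.~Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77 (1980).

\bibitem{Th86} H.~B.~Thacker. Corner transfer matrices and Lorentz invariance on a lattice. \emph{Physica D} 18 (1986).

\bibitem{Wi34} D.~V.~Widder. Necessary and sufficient conditions for the representation of a function by a doubly infinite Laplace integral. \emph{Bull. Amer. Math. Soc.} 40 (1934).

\end{thebibliography}

\end{document}
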